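\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sK}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Rescaled SIR epidemics in four dimensions converge to a renormalized super-Brownian motion with killing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
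We study the range-$R$ SIR epidemic on $\Z^4$ on the time scale $R^4$, a logarithmic factor beyond the scale on which Hong \cite{H1} obtained super-Brownian motion with drift. After a logarithmic renormalization of the infection rate, the epidemic converges to a new measure-valued process: a super-Brownian motion killed by its own occupation measure. The limit solves a renormalized martingale problem, is self-dual, and is singular with respect to super-Brownian motion with any drift. This carries the interacting limit of Lalley--Zheng \cite{LZ} to a dimension in which super-Brownian motion has no local time.
\end{abstract}

\tableofcontents

\section{Introduction}

Near its critical point, a long range particle system can have two kinds of measure-valued limit. The interaction may survive the rescaling, as Mueller and Tribe \cite{MT} showed for the contact process in $d=1$. Or it may average out to a constant drift, as Durrett and Perkins \cite{DP} showed in $d\ge2$. Both kinds occur for the susceptible/infected/recovered (SIR) epidemic. For $d\le3$, Lalley \cite{L} and Lalley--Zheng \cite{LZ} proved that village versions of the epidemic converge to the solution of
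\begin{equation}\label{eq:LZ}
X_t(\phi)=X_0(\phi)+\int_0^tX_s\Big(\frac\Delta6\phi+\theta\phi\Big)ds-\int_0^tX_s(L_s\phi)\,ds+M_t(\phi),
\end{equation}
where $L_s$ is the local time of $X$ and $M(\phi)$ is a martingale. Lalley, Perkins and Zheng \cite{LPZ} found a phase transition for this process in $d=2,3$. For $d\ge4$ super-Brownian motion has no local time, so \eqref{eq:LZ} loses its meaning, and Hong \cite{H1} obtained super-Brownian motion with drift instead.

The upper critical dimension of the epidemic, however, is predicted to be six \cite{CG,J}; see \cite{BH} for super-Brownian limits of percolation above six dimensions. This suggests that a drift is not the whole story in $d=4$. We show that \eqref{eq:LZ} has a renormalized four-dimensional version, and that the epidemic converges to it.

Write $|x|$ for the $l^\infty$ norm and $B(x,r)$ for its closed balls. For $R\in\mathbb N$ put
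\[
N=R^4,\qquad \LL=N^{-3/4}\Z^4,\qquad \cN=\{y\in\LL:0<|y|\le N^{-1/2}\}.
\]
This is the range-$R$ lattice with space divided by $R\sqrt N$. Each site is susceptible, infected or recovered, and the rescaled epidemic evolves by three rules.

\smallskip\noindent
(a) An infected site recovers at rate $N$, and then stays recovered.\\
(b) At rate $N+\theta_N$, an infected site $x$ tries to infect a uniformly chosen site of $x+\cN$.\\
(c) The attempt succeeds if and only if the target is susceptible.

\smallskip\noindent
Let $\xi_t$ be the set of infected sites, and define
\[
X^N_t=\frac1N\sum_{x\in\xi_t}\delta_x,\qquad L_t^N=\int_0^tX_s^N\,ds.
\]
Fix a nonzero, compactly supported Lipschitz function $u_0\ge0$. At time zero, sites $x$ are infected independently with probability $N^{-2}u_0(x)$, and the others are susceptible.

\textbf{The choice of scale.} An outbreak that lasts $n$ generations in $d$ dimensions visits about $n^2$ sites in a region containing $R^dn^{d/2}$ sites. This depletion matters when it is of order $1/n$, that is, when $n=R^{2d/(6-d)}$. In $d=4$ this gives $n=R^4$. In addition, the close relatives of a particle use up a fraction of order $R^{-4}\log n$ of its neighbours. The scale in \cite{H1} is $n\log n=R^4$, where this second effect produces the drift and the first is invisible. On our scale the second effect diverges, and $\theta_N$ has to compensate for it.

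For $n\ge2$ let $U_n$ be the density at $0$ of a sum of $n$ independent uniform variables on $[-1,1]^4$, and let $U_1=0$. Put $q_j(\tau)=\sum_{n\ge0}e^{-\tau}\frac{\tau^n}{n!}U_{n+j}$ and
\begin{equation}\label{eq:b}
b=\frac9{4\pi^2},\qquad b_*=b\log4+\lim_{s\to\infty}\Big[\int_0^s\Big(q_1(\tau)+2\int_\tau^{2\tau}q_2(v)\,dv\Big)d\tau-b\log s\Big].
\end{equation}
The limit exists by Lemma \ref{l:rw}. Let $p_t$ be the heat kernel of $\Delta/6$ on $\R^4$, so that $p_t(0)=b/t^2$. Write $K_\eps\mu=p_\eps*\mu$ and $c_\eps=b\log(1/\eps)$. For a measure-valued path $X$ with $L_t=\int_0^tX_sds$, set
\begin{equation}\label{eq:Aeps}
A^\eps_t(\phi)=\int_0^t\!\!\int(K_\eps L_s-c_\eps)\,K_\eps X_s\,\phi\,dy\,ds=\int\Big(\frac12(K_\eps L_t)^2-c_\eps K_\eps L_t\Big)\phi\,dy.
\end{equation}
Let $M_F(\R^4)$ be the space of finite measures with the weak topology.

\begin{theorem}\label{t:main}
Let $\theta\in\R$ and $\theta_N=b\log N+b_*+\theta$. As $R\to\infty$, $X^N$ converges weakly in $D([0,\infty),M_F(\R^4))$ to a continuous process $X$ with $X_0=u_0\,dx$. The limit has the following properties.

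\smallskip\noindent
(i) For $\phi\in C^3_c(\R^4)$ and $t\ge0$, the limit $A_t(\phi)=\lim_{\eps\downarrow0}A_t^\eps(\phi)$ exists in $L^2$, and
\begin{equation}\label{eq:MP}
X_t(\phi)=X_0(\phi)+\int_0^tX_s\Big(\frac\Delta6\phi+\theta\phi\Big)ds-A_t(\phi)+M_t(\phi),
\end{equation}
where $M(\phi)$ is a continuous martingale with $\la M(\phi)\ra_t=2\int_0^tX_s(\phi^2)ds$.

\smallskip\noindent
(ii) If $u,v$ are two initial densities as above, then $\E_u\,e^{-L_t(v)/2}=\E_v\,e^{-L_t(u)/2}$ for all $t\ge0$.
\end{theorem}

For $d\le3$, the solution of \eqref{eq:LZ} can be built from super-Brownian motion by Dawson's Girsanov theorem. Our second result shows that no change of measure can produce $X$.

\begin{theorem}\label{t:sing}
For every $T>0$ and $\theta_0\in\R$, the law of $(X_t)_{t\le T}$ is singular with respect to the law of super-Brownian motion started from $u_0\,dx$ with branching rate $2$, diffusion coefficient $1/3$ and drift $\theta_0$.
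\end{theorem}

\begin{remark}
(a) The proof shows that all mixed moments converge at a polynomial rate in $R$. We do not prove that \eqref{eq:MP} alone determines the law of $X$, and we do not study its critical value.

(b) Our $b$ is half of the constant $b_4$ in \cite{H1}. The difference appears to come from the step there that counts labels in place of visited sites. A parent is relabelled at each birth, so a site carries two labels on average. In discrete time the branching variance is halved, and $\frac b2\log N=\frac9{2\pi^2}\log R$ agrees with the constant in \cite{H2}. We use no result from either paper.
\end{remark}

The counterterm in $d=5$ is a power of $N$, and our proof does not cover that case.

\begin{conjecture}
In $d=5$, with $N=R^{10}$ and a suitable $\theta_N$, the rescaled epidemics converge to a process that is singular with respect to super-Brownian motion.
\end{conjecture}

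We now outline the proof. Since we have no uniqueness theorem for \eqref{eq:MP}, we compare two lattice epidemics with different ranges directly. The first, $X$, runs for time $s$. The second, $\hat X$, runs for time $T-s$ and is killed by the potential $K_\eps L_s$ that $X$ has left behind. We show that
\[
\E\exp\big(-\tfrac12\hat L_{T-s}(K_\eps X_s)\big)
\]
is almost constant in $s$, once a term recording the observable is included. The main cancellation comes from Girsanov's formula: the effect of the growing potential exactly offsets the branching noise of $\hat X$. What is left is the difference between the true collision term and its mollified version, which we show to be polynomially small. The Laplace functionals are then Cauchy at a polynomial rate. Because of this rate, all a priori bounds may lose a factor $N^{o(1)}$, and uniform bounds are recovered at the end.

Several ideas have earlier sources. Averaging the collisions between close relatives comes from \cite{DP}. Approximate duality was used by Mytnik \cite{My} for the two-population competition model of Evans and Perkins \cite{EP}. The one-dimensional contact process limit has a Laplace self-duality \cite{HT}, and Theorem \ref{t:main}(ii) is a rigorous form of the time-reversal symmetry of the field theory in \cite{J}. For super-Brownian motion itself, Rosen \cite{Ro} renormalized the self-intersection local time. In \eqref{eq:MP} such a functional drives the process.

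\section{Proof of the main result}\label{s:main}

We identify a kernel $h$ on $\LL$ with the operator of convolution by $h$. Products of kernels are compositions, and a dot between kernels denotes the pointwise product. Let $J$ be the uniform probability on $\cN$, and $\bar J$ the uniform probability on $\LL\cap B(0,2N^{-1/2})$. Put
\[
P_t=e^{tN(J-I)},\qquad G=\int_0^\infty e^{-v}P_v\,dv,\qquad \la f,g\ra=N^{-3}\sum_{x\in\LL}f(x)g(x).
\]
The random walk estimates that we need are in Lemma \ref{l:rw}.

The duality requires a slightly larger class of epidemics. Write $\|g\|_{BL}=\|g\|_\infty+\mathrm{Lip}(g)$. Fix $T\ge1$, $k\in\mathbb N$, $C_0\ge\|u_0\|_{BL}$ and a nondecreasing sequence $1\le\Lambda_N=N^{o(1)}$. Let $\cG_N$ be the set of $g\ge0$ with $\|g\|_{BL}\le C_0$ and support in $B(0,\log^2N)$.

An \emph{admissible epidemic} is specified by at most $k$ times $s_i\in[0,T]$, functions $g_i\in\cG_N$, and a potential $V:\R^4\to[0,\Lambda_N]$. All sites start susceptible. At time $s_i$, each site $x$ independently receives a seed with probability $N^{-2}g_i(x)$, and the seed infects it if it is susceptible. Let $\zeta_t$ be the set of sites infected at some time up to $t$. Apart from seeding, $x$ becomes infected at rate $\lambda^+_t(x)$ and recovers at rate $\lambda_t^-(x)$, where
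\begin{equation}\label{eq:rates}
\lambda^+_t=e^{-V/2N}(N+\theta_N)\,(J1_{\xi_t})\,1_{\zeta_t^c},\qquad \lambda_t^-=e^{V/2N}N\,1_{\xi_t}.
\end{equation}
The epidemic of Theorem \ref{t:main} has $V=0$ and one seeding, at time $0$. We often drop the superscript $N$, and $\cF_t$ denotes the natural filtration. Define
\begin{gather*}
u_t=N^21_{\xi_t},\qquad z_t=N1_{\zeta_t},\qquad \ell_t=\int_0^tu_s\,ds,\\
\rho^+=N^2\lambda^+-NJu,\quad \rho^-=N^2\lambda^--Nu,\quad \rho=\rho^+-\rho^-,\quad\bar\rho=|\rho^+|+|\rho^-|.
\end{gather*}
(The symbol $u_0$ is kept for the initial density.) Then $X_t(f)=\la u_t,f\ra$, and
\begin{equation}\label{eq:dec}
X_t(f)=\sum_{s_i\le t}S_i(f)+\int_0^tD_s(f)\,ds+M_t(f),\qquad D_s(f)=\la N(J-I)u_s+\rho_s,f\ra.
\end{equation}
Here $S_i$ puts mass $1/N$ on each successful seed. The martingale $M_t(f)$ is $N^{-1}\sum_xf(x)$ times the compensated number of infections minus recoveries at $x$, seeds excluded. Its jumps are at most $\|f\|_\infty/N$, and
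\begin{equation}\label{eq:br}
\frac d{dt}\la M(f)\ra_t=\Big\la Ju_t+u_t+\frac{\rho_t^++\rho_t^-}N,f^2\Big\ra\le2X_t\big((I+J)f^2\big).
\end{equation}
Expanding \eqref{eq:rates} gives $\rho\le\theta_NJu$ and
\begin{align}
\rho&=(\theta_N-\tfrac V2-z)Ju-\tfrac V2u+O(N^{-1+o(1)})\big((1+z)Ju+u\big),\label{eq:rho}\\
J\bar\rho&\le C(\theta_N+\Lambda_N+\|Jz\|_\infty)\,\bar Ju.\label{eq:rhobar}
\end{align}
For \eqref{eq:rhobar}, note that $Ju(y+e)\le C\bar Ju(y)$ for $e\in\cN$.

\medskip\noindent\textbf{Convention on constants.} Throughout, $N$ is large. Constants may depend on $\theta,T,k,C_0,u_0$ and $(\Lambda_N)$. For a random variable $Y$ and a number $B$, we write $Y\preceq B$ if
\[
\|Y\|_p\le C_{p,\eta}N^\eta B\qquad\text{for all }p\ge1,\ \eta>0,
\]
uniformly in times, sites, test functions, seeds and potentials. The letter $\Xi$ denotes a nonnegative variable with $\Xi\preceq1$. We call $Y$ \emph{negligible} if $Y\preceq N^{-c}\eps^{-C}$ for absolute constants $c,C>0$. We always take $N^{-a_0}\le\eps\le1/8$, where the absolute constant $a_0\in(0,1/4)$ is so small that every negligible quantity below is $\preceq\eps$. Put
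\[
K=K_\eps,\qquad \sigma=\eps^{2/3},\qquad\delta=\eps^{1/3}.
\]

We use three standard facts repeatedly. First, if $\|Y\|_2\le N^C$, then $\E[\Xi|Y|]\preceq\E|Y|+N^{-10}$. Second, a martingale $M$ with jumps at most $j$ satisfies, for $p\geq2$, the Burkholder--Rosenthal inequality \cite{Bu}
\begin{equation}\label{eq:BR}
\big\|\sup|M|\big\|_p\le C_p\big(\|\la M\ra\|_{p/2}^{1/2}+j\big).
\end{equation}
Third, if the seeds lie in $B(0,\varrho)$, then domination by a branching random walk gives
\begin{equation}\label{eq:loc}
\E\sum_{x\in\zeta_T}e^{|x|}\le N^Ce^{\varrho}.
\end{equation}
By \eqref{eq:loc} and the exponential tails of our kernels, the suprema over $x\in\LL$ below can be restricted to $|x|\le N$. By a union bound they then cost only a factor $N^{o(1)}$.

For $f\ge0$ on $\LL$ define
\[
\|f\|_\star=\la f,1\ra+\frac{\|f\|_\infty}N+\int_0^T\|P_vf\|_\infty\,dv.
\]
Convolution with a probability kernel does not increase this norm, and $\|f^2\|_\star\le\|f\|_\infty\|f\|_\star$.

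\begin{proposition}\label{p:bounds}
For an admissible epidemic, $t\le T$ and deterministic $f\ge0$,

\noindent(i) $X_t(1)\preceq1$ and $X_t(f)\preceq\|f\|_\star$;

\noindent(ii) $\|\bar Jz_T\|_\infty+\|\bar J\ell_T\|_\infty+\|G\bar Ju_t\|_\infty\preceq1$;

\noindent(iii) $\sup_x\E u_t(x)\preceq1$.
\end{proposition}

For $v\ge\eps$ we have $p_v(y)\le Cp_{2v}(y')$ whenever $|y-y'|\le2N^{-1/2}$. Also $\|p_v(y-\cdot)\|_\star\le C(1+1/v)$ by Lemma \ref{l:rw}(a). Hence the proposition and \eqref{eq:rhobar} give
\begin{equation}\label{eq:cons}
J\bar\rho_t\le\Xi\,\bar Ju_t,\qquad\|KL_T\|_\infty\preceq1,\qquad\|p_v*X_t\|_\infty\preceq1+1/v\quad(v\ge\eps).
\end{equation}

A particle at $x$ loses its attempts at a rate close to $Jz_t(x)$. We compare this collision term with its mollified version by means of
\begin{equation}\label{eq:R}
\cR_t(y)=(\theta_N-\theta-c_\eps)KX_t(y)-X_t\big(p_\eps(y-\cdot)Jz_t\big)+KX_t(y)\,KL_t(y),\qquad y\in\R^4.
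\end{equation}
Note that $|\cR_t|\le\Xi\,KX_t$. Let $\mu$ be a finite signed measure and $f=K\mu$. Taylor's formula gives $N(J-I)f=\frac\Delta6f+O(R^{-1}\|f\|_{C^3})$. Moreover $\la zJu,f\ra=X(J(zf))$ differs from $X(fJz)$ by at most $CN^{-1/2}\|\nabla f\|_\infty\|Jz\|_\infty X(1)$. So \eqref{eq:rho} yields, pathwise,
\begin{equation}\label{eq:drift}
D_t(f)=X_t\Big(\Big(\frac\Delta6+\theta+c_\eps-V\Big)f\Big)-\mu(KX_t\,KL_t)+\mu(\cR_t)+\text{error}.
\end{equation}
The error is at most $(1+\mathrm{Lip}(V))|\mu|(1)$ times a negligible variable that does not depend on $\mu$.

\begin{proposition}\label{p:coll}
Consider an admissible epidemic.

\noindent(i) If $\delta\le t\le T$ and no seeding time lies in $(t-\delta,t]$, then for all $y\in\R^4$,
\[
\E\big|\E[\cR_t(y)\mid\cF_{t-\delta}]\big|\preceq\eps^{1/6}.
\]
(ii) For $t\le T$ and every deterministic finite signed measure $\mu$,
\[
\E\Big|\int_0^t\mu(\cR_s)\,ds\Big|\preceq\eps^{1/6}\,\big\|K|\mu|\big\|_\star.
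\]
\end{proposition}

\begin{proposition}\label{p:dual}
Let $N\le N'\le16N$ be fourth powers, $t_1,\dots,t_k\in[0,T]$ and $g_1,\dots,g_k\in\cG_N$. Let $L$ be the occupation measure of the epidemic in Theorem \ref{t:main}. Let $\hat L$ be that of the admissible epidemic with parameter $N'$, potential $0$, and seeds $g_i$ at the times $T-t_i$. Then
\[
\Big|\E\exp\Big(-\frac12\sum_iL_{t_i}(g_i)\Big)-\E\exp\Big(-\frac12\hat L_T(u_0)\Big)\Big|\preceq\eps^{1/6}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main} assuming Propositions \ref{p:bounds}--\ref{p:dual}]
Apply Proposition \ref{p:dual} to the pairs $(N,N')$ and $(N',N')$, with $\eps=N^{-a_0}$. With $\kappa=a_0/7$ we get
\begin{equation}\label{eq:cauchy}
\Big|\E e^{-\frac12\sum_iL^N_{t_i}(g_i)}-\E e^{-\frac12\sum_iL^{N'}_{t_i}(g_i)}\Big|\le CN^{-\kappa}
\end{equation}
for $N\le N'\le16N$ and $g_i\in\cG_N$. Summing along $R,2R,4R,\dots$ extends this to all $N'\ge N$.

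\emph{Step 1: moments.} Let $\|\phi\|_{BL}\le1$, $1/N\le h\le1$ and $s\le t\le s+h$. By \eqref{eq:dec},
\begin{equation}\label{eq:duh}
X_t(\phi)=X_s(P_{t-s}\phi)+\int_s^t\la\rho_v,P_{t-v}\phi\ra\,dv+\int_s^t\!\!\int P_{t-v}\phi\,dM.
\end{equation}
We have $\|P_{t-s}\phi-\phi\|_\infty\le C\sqrt h$ and $\la\bar\rho_v,1\ra\preceq1$. Also $\|N(J-I)\phi\|_\infty\le\sqrt N$. So \eqref{eq:duh}, \eqref{eq:dec} and \eqref{eq:BR} give
\begin{equation}\label{eq:inc}
X_t(\phi)-X_s(\phi)\preceq\sqrt h,\qquad\sup_{s\le t\le s+1/N}|X_t(\phi)-X_s(\phi)|\preceq N^{-1/2}.
\end{equation}
We claim that for each $j$ there is an absolute $\kappa_j\in(0,1)$ such that, for all $N'\ge N$ and $t_i\le T$,
\begin{equation}\label{eq:mom}
\Big|\E\prod_{i=1}^jX^N_{t_i}(\phi_i)-\E\prod_{i=1}^jX_{t_i}^{N'}(\phi_i)\Big|\le C_jN^{-\kappa_j}\prod_{i=1}^j\|\phi_i\|_{BL}.
\end{equation}
It suffices to treat $N'\le16N$. By multilinearity and \eqref{eq:loc} we may assume $\phi_i\in\cG_N$. We work with horizon $T+1$. Replacing $X_t$ by $(L_{t+h}-L_t)/h$ costs $\preceq\sqrt h$. For nonnegative $Y_i\preceq1$ and $0<\gamma\le1$,
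\[
\prod_iY_i-(2/\gamma)^j\prod_i(1-e^{-\gamma Y_i/2})\preceq\gamma.
\]
Take for the $Y_i$ variables of the form $L_s(\phi_i)$, expand the second product, and use \eqref{eq:cauchy}. The left side of \eqref{eq:mom} is then $\preceq\sqrt h+h^{-j}(\gamma+\gamma^{-j}N^{-\kappa})$. The choice $\gamma=N^{-\kappa/(j+1)}$, $h=\gamma^{1/(j+1)}$ proves the claim. In particular, all moments of $X_t^N(1)$ are bounded uniformly in $N$ and $t\le T$.

\emph{Step 2: convergence.} Let $h=|t-s|\in[1/N,1]$, and let $N_0$ be a sufficiently large fourth power of order $h^{-2/\kappa_4}$. If $N\le N_0$, use \eqref{eq:inc}. If $N>N_0$, use \eqref{eq:inc} for $N_0$, and then \eqref{eq:mom}. In both cases
\begin{equation}\label{eq:kol}
\E|X^N_t(\phi)-X^N_s(\phi)|^4\le C_\eta N_0^\eta h^2+CN_0^{-\kappa_4}\le Ch^{3/2}.
\end{equation}
Kolmogorov's criterion on the grid of mesh $1/N$ and the second bound in \eqref{eq:inc} show that $X^N(\phi)$ is $C$-tight. The resulting estimates on the modulus of continuity are uniform over $\|\phi\|_{BL}\le1$.

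Let $\phi_\varrho=(|x|-\varrho)^+\wedge1$. By \eqref{eq:mom} and \eqref{eq:loc}, $\E X^N_t(\phi_\varrho)\le CN_1^{-\kappa_1}+N_1^Ce^{-\varrho}$ for all $N\ge N_1$ and all large $N_1$. Together with the uniform modulus of continuity, this gives compact containment. Hence $(X^N)$ is $C$-tight by \cite[Theorem II.4.1]{P}. By \eqref{eq:cauchy}, all limit points have the same law for $(L_t)$, and therefore for $(X_t)$. This proves convergence. Part (ii) is the limit of Proposition \ref{p:dual} with $k=1$, $t_1=t$ and $N'=N$.

\emph{Step 3: the martingale problem.} Put $\|\phi\|_\diamond=\|\phi\|_{L^1}+\|\phi\|_{C^3}$. Let $A^{N,\eps}$ be the functional \eqref{eq:Aeps} of $X^N$, and set
\[
\mathcal D^{N,\eps}_t=X_t^N(\phi)-X_0^N(\phi)-L^N_t\Big(\frac\Delta6\phi+\theta\phi\Big)+A_t^{N,\eps}(\phi)-M_t^N(\phi).
\]
Apply \eqref{eq:dec}, \eqref{eq:drift} and Proposition \ref{p:coll}(ii) with $\mu=\phi\,dy$, and use $\|K\phi-\phi\|_{C^2}\le C\sqrt\eps\|\phi\|_{C^3}$. We get $\E|\mathcal D_t^{N,\eps}|\preceq\eps^{1/6}\|\phi\|_\diamond$. We also have $\mathcal D_t^{N,\eps}\preceq\|\phi\|_\diamond$ by \eqref{eq:cons}. So for any fixed $a\in(0,a_0]$,
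\begin{equation}\label{eq:D}
\|\mathcal D^{N,\eps}_t\|_2\le C\eps^{1/13}\|\phi\|_\diamond\qquad\text{when }N^{-a}\le\eps\le4N^{-a}.
\end{equation}

For small $\eps$, let $N(\eps)$ be the least fourth power with $N^{-a}\le\eps/2$. Then \eqref{eq:D} applies to both $\eps$ and $\eps/2$ at $N=N(\eps)$. Now $\E(A_t^{N,\eps}(\phi)-A_t^{N,\eps/2}(\phi))^2$ is an integral of moments of order at most four of variables $X_s^N(p_v(y-\cdot))$ with $v\ge\eps/2$. By \eqref{eq:mom}, it changes by at most $C\eps^{-C_1}N(\eps)^{-\kappa'}\|\phi\|_\diamond^2$ when $N(\eps)$ is replaced by a larger $N$. Here $\kappa'=\min_{j\le4}\kappa_j$ and $C_1$ is absolute. Choose $a$ so small that $\eps^{-C_1}N(\eps)^{-\kappa'}\le\eps$. Then
\[
\|A_t^{N,\eps}(\phi)-A_t^{N,\eps/2}(\phi)\|_2\le C\eps^{1/13}\|\phi\|_\diamond\qquad\text{for all }N\ge N(\eps).
\]
Summing over dyadic scales extends \eqref{eq:D} to all small $\eps\ge N^{-a}$.

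By \eqref{eq:br}, $\la M^N(\phi)\ra_t-2L^N_t(\phi^2)\preceq N^{-1/2}$, and the jumps of $M^N(\phi)$ tend to zero. So, along a subsequence, $(X^N,M^N(\phi))$ converges to $(X,M(\phi))$, where $M(\phi)$ is a continuous martingale with bracket $2L_t(\phi^2)$. Define $A_t(\phi)$ by \eqref{eq:MP}. Fatou's lemma gives
\begin{equation}\label{eq:rate}
\|A_t(\phi)-A^\eps_t(\phi)\|_2\le C\eps^{1/13}\|\phi\|_\diamond.
\end{equation}
In particular $M(\phi)$ is adapted to the completed filtration of $X$. This proves (i).
\end{proof}

We record one more estimate. By \eqref{eq:cons}, $\partial_tA^{N,\eps}_t(\phi)\preceq\|\phi\|_\infty$. Transferring the second moment from $N(\eps)$ to the limit as in Step 3 gives $\|\partial_tA_t^\eps(\phi)\|_2\le C_\phi\eps^{-1/100}$. With \eqref{eq:rate} and $\eps=|t-s|^{13}$ we obtain, for $|t-s|$ small,
\begin{equation}\label{eq:hol}
\|A_t(\phi)-A_s(\phi)\|_2\le C_\phi|t-s|^{3/4}.
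\end{equation}

Propositions \ref{p:bounds}, \ref{p:coll} and \ref{p:dual} are proved in Sections \ref{s:bounds}, \ref{s:coll} and \ref{s:dual}.

\section{Upper bounds for the epidemic}\label{s:bounds}

This section proves Proposition \ref{p:bounds}. Domination by a branching random walk loses a factor $e^{\theta_NT}$, a power of $N$, so the collisions must be used. We first reduce everything to a bound on the total mass. The \emph{single-site epidemic} has $V=0$, no seeds, and $\xi_0=\{0\}$.

\subsection{Local bounds}

\begin{lemma}\label{l:local}
Let $T'\le T$. Consider an admissible epidemic or the single-site epidemic, and suppose that $X_t(1)\preceq1$ for $t\le T'$. Then parts (i) and (ii) of Proposition \ref{p:bounds} hold on $[0,T']$. In the admissible case, so does (iii).
\end{lemma}

\begin{proof}
Since $\rho\le\theta_NJu$,
\begin{equation}\label{eq:mild}
X_t(f)\le\sum_{s_i\le t}S_i(P_{t-s_i}f)+\theta_N\int_0^tX_s(JP_{t-s}f)\,ds+\int_0^t\!\!\int P_{t-s}f\,dM.
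\end{equation}
For the single-site epidemic the sum is replaced by $X_0(P_tf)$. Let $p\ge2$, and let $a_p$ be the supremum of $\|X_t(f)\|_p/\|f\|_\star$ over $t\le T'$ and $f\ge0$. It is finite because $X_t(f)\le N\|f\|_\star X_t(1)$.

By Rosenthal's inequality, the first term of \eqref{eq:mild} is $\preceq\la f,1\ra+\|f\|_\infty/N$. Split the second term at $t-s=1/(2\theta_N)$. The recent part has $L^p$ norm at most $\frac12a_p\|f\|_\star$. The earlier part is $\preceq\la f,1\ra$, by Lemma \ref{l:rw}(a) and the hypothesis. By \eqref{eq:br}, the bracket of the third term has $L^{p/2}$ norm at most
\[
4a_p\int_0^t\|P_vf\|_\infty\|f\|_\star\,dv\le4a_p\|f\|_\star^2.
\]
Thus $a_p\le N^{o(1)}+\frac12a_p+C_p\sqrt{a_p}$, which proves (i). For (iii), take expectations in \eqref{eq:mild} with $f=N^31_{\{x\}}$ and split the integral in the same way.

For (ii), let $f_x=N^3(G\bar J)(x-\cdot)$. By Lemma \ref{l:rw}(a), $\|P_vf_x\|_\infty\le C/(v+N^{-1})$. So $\|f_x\|_\star\le C\log N$, and $G\bar Ju_t(x)=X_t(f_x)\preceq1$. Since $N(J-I)G=G-I$, \eqref{eq:dec} gives
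\[
\bar J\ell_{T'}(x)\le\sum_iS_i(f_x)+\int_0^{T'}X_s\big((I+\theta_NJ)f_x\big)ds+M_{T'}(f_x).
\]
The first two terms are $\preceq1$, and the martingale has bounded jumps.

Define $\tilde f_x$ like $f_x$, with $\bar J$ replaced by the uniform probability on $\LL\cap B(0,5N^{-1/2})$. Then $(I+J)f_x^2\le C\bar J\tilde f_x^2$, and
\[
\la\tilde f_x,\tilde f_x\ra\le C\int_0^\infty\!\!\int_0^\infty e^{-v-v'}(v+v'+N^{-1})^{-2}\,dv\,dv'\le C\log N.
\]
The bracket of $M(f_x)$ is at most $C\la\bar J\ell_{T'},\tilde f_x^2\ra$. So the finite number $a_p'=\sup_x\|\bar J\ell_{T'}(x)\|_p$ satisfies $a_p'\le N^{o(1)}+C_p\sqrt{a_p'\log N}$. Hence $\bar J\ell_{T'}(x)\preceq1$.

Finally, $\bar Jz_t(x)$ increases by bounded jumps. The seeds contribute $\preceq1$. The remaining jumps have compensator $\int\bar J(N\lambda^+_s)(x)\,ds\le2J\bar J\ell_{T'}(x)\preceq1$. So \eqref{eq:BR} gives $\bar Jz_{T'}(x)\preceq1$.
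\end{proof}

\subsection{A product formula}

Assume the hypotheses of Lemma \ref{l:local}. Let $0\le t_0<t\le T'$ with $t-t_0\le1$, and suppose that no seeding time lies in $(t_0,t]$. For $s\in[t_0,t]$ and $r=t-s$, put
\begin{gather*}
\Gamma_r^-=\int_0^rJP_v\,dv,\qquad\Gamma_r^+=\Gamma_r^-+N^{-1}I,\qquad\sK=JP_\eps,\\
\alpha_s=P_ru_s,\qquad\beta_s=J(z_s+\Gamma_r^-u_s),\qquad Q^0_s=\sK(\alpha_s\beta_s),\qquad Q_s^1=(\sK\alpha_s)(\sK\beta_s).
\end{gather*}
Thus $\alpha_s$ and $\beta_s$ are the forecasts of $u_t$ and $Jz_t$ made at time $s$ by a critical branching random walk. Define the kernels
\[
H_r^{0,\pm}=N^3\,\sK\big(P_r\cdot J\Gamma_r^\pm\big),\qquad H_r^{1,\pm}=N^3\,(\sK P_r)\cdot(\sK J\Gamma_r^\pm),
\]
and let $m_i(r)$ be the total mass of $H^{i,+}_r+H_r^{i,-}$. By symmetry of the kernels,
\begin{equation}\label{eq:m}
m_0(r)=N^2JP_r(0)+2N^3\!\int_r^{2r}\!J^2P_v(0)\,dv,\qquad m_1(r)=N^3\,\sK^2JP_r(\Gamma_r^++\Gamma_r^-)(0).
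\end{equation}

\begin{lemma}\label{l:prod}
We have $\|\beta_s\|_\infty\preceq1$. For $i=0,1$ and $y\in\LL$, the process $Q_s^i(y)$ is a martingale plus the time integral of
\begin{equation}\label{eq:prod}
H^{i,+}_r\Big(Ju_s+\frac{\rho_s^+}N\Big)(y)+H_r^{i,-}\Big(u_s+\frac{\rho_s^-}N\Big)(y)+\mathcal E^i_s(y),\qquad|\mathcal E_s^i|\le\Xi\,P_{\eps+r}\bar Ju_s.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\beta_s$ follows from Lemma \ref{l:local}, since $\Gamma^-_r\le eGJ$. The drift of $\alpha$ is $P_r\rho_s$. Since $\Gamma_r^-N(J-I)=(P_r-I)J$, the drift of $\beta$ is $J(\rho^+_s/N+\Gamma^-_r\rho_s)$. By \eqref{eq:rhobar} and $u\le Nz$, this is at most $\Xi(\bar Jz_s+GJ\bar Ju_s)$ in absolute value, so its supremum is $\preceq1$. In the product rule, the two drifts therefore give the term $\mathcal E^i_s$.

An infection or recovery at $w$ changes $\alpha$ by $\pm N^2P_r(\cdot-w)$ and $\beta$ by $\pm N^2J\Gamma_r^\pm(\cdot-w)$. These events have rates $\lambda^\pm(w)$, with $N\lambda^+=Ju+\rho^+/N$ and $N\lambda^-=u+\rho^-/N$. The bracket therefore gives the first two terms of \eqref{eq:prod}.
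\end{proof}

\subsection{The total mass}

\begin{proof}[Proof of Proposition \ref{p:bounds}]
By Lemma \ref{l:local} it suffices to show $X_t(1)\preceq1$. Fix $\eta\in(0,1/2)$ and let $h=N^{-\eta}$.

\emph{Step 1: one site.} Let $n(t)=\E|\xi_t|$ for the single-site epidemic, with $t\le h$. The size $|\xi_t|$ is dominated by a birth and death process with rates $N+\theta_N$ and $N$. This process has mean at most $2$, and given survival it is geometric with mean at most $CNh$. Hence
\begin{equation}\label{eq:geom}
\E\big[|\xi_t|^2e^{|\xi_t|/N}\big]\le CNh,
\end{equation}
and Lemmas \ref{l:local} and \ref{l:prod} apply with $T'=h$. We have
\[
n'(t)=\theta_Nn(t)-(N+\theta_N)\,\E\la u_t,Jz_t\ra.
\]
This gives first $n'\preceq1$, and so $n(t)-1\preceq h$. Next, sum \eqref{eq:prod} over $y$, with $i=0$ and $t_0=0$, and discard $Q^0_0\ge0$. All the errors are at most $N^{o(1)}h$ after multiplication by $N$, so
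\[
N\,\E\la u_t,Jz_t\ra\ge\int_0^tm_0(r)\,dr-N^{o(1)}h.
\]
By Lemma \ref{l:rw}(c), $n'(t)\le b\log(1/t)+C$; for $t<1/N$ this follows from the size of $\theta_N$ alone. Hence $n(t)\le1+h(b\eta\log N+C)$. Using \eqref{eq:geom} and $e^x\le1+x+x^2e^x$, we get
\begin{equation}\label{eq:exp}
\E e^{\gamma|\xi_t|/N}\le\exp(\gamma e^{h\Theta}/N)\quad\text{for }0\le\gamma\le1,\ t\le h,\qquad\text{where }\Theta=b\eta\log N+C.
\end{equation}

\emph{Step 2: restarting.} We use a first-visit coupling, as in \cite{H2}. A \emph{clock} consists of an exponential lifetime of rate $N$ and a rate $N+\theta_N$ Poisson process of attempts, marked with uniform displacements in $\cN$. Give each site an independent clock, which starts when the site is infected. Build the admissible epidemic from these clocks. The potential only deletes attempts and shortens lifetimes.

Now define a population of individuals that may share sites. Every seed, successful or not, creates an individual that founds a family. At each multiple of $h$, all families are dissolved and every living individual founds a new one. An attempt creates a member of the same family, unless that family has already occupied the target. The first individual ever to occupy a site uses the clock of that site, and all other individuals use fresh clocks. Each individual thus receives an unused clock. So families evolve as independent translates of the single-site epidemic. Let $NW_t$ be the population size.

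No site is infected in the epidemic before it is occupied by the population. Indeed, suppose this holds for $x$, and $x$ infects $y$ at age $s$. The first occupant of $x$ makes the same attempt at age $s$. Whether or not it succeeds, $y$ has been occupied by then. The claim follows by induction, and it implies $L_T(1)\le\int_0^TW_s\,ds$.

Take $\gamma=e^{-(T+1)\Theta}\log^{-8}N$, and apply \eqref{eq:exp} over at most $(T+1)/h$ periods. The number $S$ of seeds is a sum of independent Bernoulli variables with mean at most $CN\log^8N$. Hence
\[
\E e^{\gamma W_s}\le\E\exp\big(S/(N\log^8N)\big)\le C,\qquad s\le T.
\]
So $\|L_T(1)\|_p\le C_pN^{b\eta(T+1)}\log^8N$. As $\eta$ is arbitrary, $L_T(1)\preceq1$. Finally, $X_t(1)\le S/N+\theta_NL_T(1)+|M_t(1)|\preceq1$ by \eqref{eq:br} and \eqref{eq:BR}.
\end{proof}

\section{Convergence of the collision term}\label{s:coll}

We use three time scales, $\eps\ll\sigma\ll\delta$. Over the last $\sigma$ units of time, the true and the mollified collision terms differ only through their brackets. Looking back a further time $\delta$ turns this difference into a constant multiple of the density.

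\begin{proof}[Proof of Proposition \ref{p:coll}(i)]
Use Lemma \ref{l:prod} with $t_0=t-\sigma$. The gradient of $\cR_t$ is $\preceq\eps^{-C}$, so we may take $y\in\LL$.

\emph{Step 1: passing to lattice kernels.} The process $z_t-\ell_t$ consists of the seeds, the drift $(J-I)u+\rho^+/N$, and a martingale. Test it against $f=p_\eps(y-\cdot)$. The seeds give $\preceq\|f\|_\infty/N$, and the drift gives $\preceq N^{-1/2}\|f\|_{BL}$. The martingale has jumps at most $N^{-2}\|f\|_\infty$ and bracket at most $CN^{-2}\|f\|_\infty^2L_T(1)$. So $\la z_t,f\ra-KL_t(y)$ is negligible. By Lemma \ref{l:rw}(b),
\begin{equation}\label{eq:Rlat}
\cR_t(y)=(\theta_N-\theta-c_\eps)\,\sK u_t(y)-Q_t^0(y)+Q_t^1(y)+\text{negligible}.
\end{equation}

\emph{Step 2: the values at time $t_0$.} We have
\[
|Q^0_{t_0}(y)-Q^1_{t_0}(y)|\le\|\beta_{t_0}\|_\infty\sum_{x,x'}\sK(y-x)\sK(y-x')\,|\alpha_{t_0}(x)-\alpha_{t_0}(x')|.
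\]
Recall that $\alpha_{t_0}=P_\sigma u_{t_0}$. By Lemma \ref{l:rw}(b) and Proposition \ref{p:bounds}(iii), the expectation of the right side is $\preceq\sqrt{\eps/\sigma}=\eps^{1/6}$.

\emph{Step 3: averaging.} Call a kernel $h\ge0$ \emph{$w$-regular} if $h\le J\tilde h$ for some $\tilde h\ge0$ with
\[
\sum_x\tilde h(x)\le w,\qquad\sum_x|x|\tilde h(x)\le w\sqrt\sigma.
\]
For such $h$, \eqref{eq:cons} and Proposition \ref{p:bounds}(iii) give $\E\,hP_v\bar\rho_s(y)\preceq w$ for all $v\ge0$. Let $|h|=\sum_xh(x)$ and $\bar u=P_\delta u_{t-\delta}$. For $s=t-r\in[t_0,t]$, Lemma \ref{l:rw}(b) gives
\[
\sum_x\big|hP_{\delta-r}(x)-|h|P_\delta(x)\big|\preceq w\sqrt{\sigma/\delta}.
\]
Use \eqref{eq:duh} from time $t-\delta$ to time $s$, and Proposition \ref{p:bounds}(iii) once more. We obtain
\begin{equation}\label{eq:avg}
\E\Big|\E[hu_s(y)\mid\cF_{t-\delta}]-|h|\,\bar u(y)\Big|\preceq w\big(\delta+\sqrt{\sigma/\delta}\big)\preceq w\,\eps^{1/6}.
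\end{equation}

The kernel $\sK$ is $C$-regular. We claim that for $r\le\sigma$ the kernels $H_r^{i,\pm}$ and $H_r^{i,+}J$ are $C/(r+N^{-1})$-regular. By Lemma \ref{l:rw}(a),
\[
N^3P_r\cdot J\Gamma_r^\pm\le CNe^{-Nr}I+\frac{C\,J\Gamma_r^\pm}{(r+N^{-1})^2},\qquad H_r^{1,\pm}\le\frac{C\,J\sK\Gamma^\pm_r}{(r+N^{-1})^2}.
\]
The kernel $\Gamma_r^\pm$ has mass at most $r+N^{-1}$ and first absolute moment at most $C(r+N^{-1})\sqrt\sigma$. The claim follows.

Now integrate \eqref{eq:prod} over $[t_0,t]$. The terms $\mathcal E^i$ contribute $\preceq\sigma$ in $L^1$, and the terms $\rho^\pm/N$ contribute $\preceq1/N$. For the remaining terms use \eqref{eq:avg}. With Step 2 and \eqref{eq:Rlat}, we get
\[
\E\big|\E[\cR_t(y)\mid\cF_{t-\delta}]-\omega\,\bar u(y)\big|\preceq\eps^{1/6},\qquad\omega=\theta_N-\theta-c_\eps-\int_0^\sigma(m_0-m_1)\,dr.
\]

\emph{Step 4: the constant.} By \eqref{eq:m} and Lemma \ref{l:rw}(b), up to negligible errors,
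\[
\int_0^\sigma m_1\,dr=\int_0^\sigma\!\!\int_0^r\frac{2b\,dv\,dr}{(r+v+2\eps)^2}=2b\log\frac{\sigma+2\eps}{2\eps}-b\log\frac{\sigma+\eps}\eps=b\log\frac\sigma{4\eps}+O\Big(\frac\eps\sigma\Big).
\]
By Lemma \ref{l:rw}(c), $\int_0^\sigma m_0\,dr=b\log(N\sigma/4)+b_*$ up to a negligible error. The difference of the two integrals is therefore $b\log N+b_*-c_\eps$, up to an error $\preceq\eps/\sigma$. So $\omega\preceq\eps^{1/3}$. Since $\E\bar u(y)\preceq1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:coll}(ii)]
Put $Y_s=\mu(\cR_s)$ and $\bar Y_s=\E[Y_s\mid\cF_{(s-\delta)^+}]$. We have $|Y_s|\le\Xi X_s(K|\mu|)$, so $Y_s\preceq\|K|\mu|\|_\star$. The variables $Y_s-\bar Y_s$ and $Y_{s'}-\bar Y_{s'}$ are orthogonal when $|s-s'|>\delta$. Hence $\int_0^t(Y_s-\bar Y_s)ds$ has $L^2$ norm $\preceq\sqrt\delta\,\|K|\mu|\|_\star$.

Outside a set of times of measure at most $(k+1)\delta$, part (i) gives $\E|\bar Y_s|\preceq\eps^{1/6}|\mu|(1)$. On the exceptional set use the bound on $Y_s$. Since $|\mu|(1)\le C\|K|\mu|\|_\star$ and $\sqrt\delta=\eps^{1/6}$, the result follows.
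\end{proof}

\section{Approximate duality}\label{s:dual}

In this section we prove Proposition \ref{p:dual}. Objects belonging to the epidemic with parameter $N'$ carry a hat. Write $\hat\E^V$ for its expectation when the potential is $V$.

Let $F$ be a function of its path up to time $t$, bounded by a polynomial in the number of jumps. Let $V^\vartheta$ be a path of potentials that is differentiable in the supremum norm, with derivative $\dot V$. By \eqref{eq:rates}, $\partial_\vartheta\log\hat\lambda^\pm=\mp\dot V/(2N')$ wherever the rate is positive. Differentiating the likelihood ratio of the jump process therefore gives
\begin{equation}\label{eq:score}
\frac d{d\vartheta}\hat\E^{V^\vartheta}F=-\frac12\,\hat\E^{V^\vartheta}\big[F\,\hat M_t(\dot V)\big].
\end{equation}
At fixed $N'$ the number of jumps has an exponential moment, by comparison with a Yule process, and this justifies the differentiation.

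\begin{proof}[Proof of Proposition \ref{p:dual}]
By \eqref{eq:cons}, we can choose $\Lambda_N=N^{o(1)}$ so that the stopping time $\tau=\inf\{s:\|KL_s\|_\infty\ge\Lambda_N\}$ is at most $T$ with probability smaller than any power of $N$. Put
\[
V_s=KL_{s\wedge\tau},\qquad I_s=\frac12\sum_iL_{s\wedge t_i}(Kg_i),\qquad W_s=\exp\Big(-I_s-\frac12\hat L_{T-s}(KX_s)\Big).
\]
Let $\E_s$ be the joint expectation under which $X$ has its usual law and, given $X$, the second epidemic has potential $V_s$. Define $\Phi(s)=\E_sW_s$.

We have $\|Kg_i-g_i\|_\infty\le C\sqrt\eps$, and $KX_0(y)-u_0(y)\preceq\sqrt\eps$ for each $y$. So $\Phi(T)$ and $\Phi(0)$ are within $\preceq\sqrt\eps$ of the two expectations in the proposition. It remains to show that $\int_0^T|\Phi'(s)|\,ds\preceq\eps^{1/6}$.

\emph{Step 1: the derivative.} Write $\hat L=\hat L_{T-s}$ and $f=K\hat L$, so that $\hat L(KX_s)=X_s(f)$. By \eqref{eq:cons}, $\|f\|_\infty\preceq1$. All the terms below have moments bounded by powers of $N$, so the event $\{\tau\le s\}$ can be ignored. Off this event, $\partial_sV_s=KX_s$.

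Apply It\^o's formula to $\hat\E^{V_s}W_s$, which is a function of $s$, $X_s$, $V_s$ and $I_s$. For almost every $s$, up to a negligible error,
\[
\Phi'(s)=\E_s\big[W_s(\Delta_1+\Delta_2+\Delta_3+\Delta_4)\big],
\]
where
\begin{align*}
\Delta_1&=-\tfrac12D_s(f)+\tfrac14X_s(f^2),&\Delta_2&=\tfrac12\hat X_{T-s}(KX_s),\\
\Delta_3&=-\tfrac12\hat M_{T-s}(KX_s),&\Delta_4&=-\tfrac12\sum_{i:\,t_i>s}X_s(Kg_i).
\end{align*}
The term $\Delta_1$ comes from the jumps of $X$, by Taylor's formula and \eqref{eq:br}. Since $W_s\le1$ before and after a jump, the third-order remainder is at most $C\|f\|_\infty^3X_s(1)/N$. The term $\Delta_2$ comes from the horizon $T-s$, the term $\Delta_3$ from \eqref{eq:score}, and $\Delta_4$ from $I_s$.

By \eqref{eq:dec} for $\hat X$, the martingale cancels in $\Delta_2+\Delta_3$:
\[
\Delta_2+\Delta_3=\frac12\sum_{i:\,t_i>s}\hat S_i(KX_s)+\frac12\int_0^{T-s}\hat D_r(KX_s)\,dr.
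\]
The seeds are independent, and those that fall on sites that are not susceptible have mass $\preceq1/N$. So $\hat S_i(KX_s)-X_s(Kg_i)$ is negligible, and the sum cancels $\Delta_4$.

Next apply \eqref{eq:drift} to both epidemics. We have $\mathrm{Lip}(V_s)\preceq\eps^{-C}$ and $\int_0^{T-s}K\hat X_r\,K\hat L_r\,dr=\frac12f^2$. Up to negligible errors,
\begin{align*}
D_s(f)&=X_s\Big(\Big(\frac\Delta6+\theta+c_\eps\Big)f\Big)-\hat L(KX_s\,KL_s)+\hat L(\cR_s),\\
\int_0^{T-s}\!\hat D_r(KX_s)\,dr&=X_s\Big(\Big(\frac\Delta6+\theta+c_\eps\Big)f\Big)-\hat L(V_s\,KX_s)-\frac12X_s(f^2)+\int_0^{T-s}\!X_s(\hat\cR_r)\,dr.
\end{align*}
Since $V_s=KL_s$, only the remainders survive:
\begin{equation}\label{eq:Phi}
\Phi'(s)=\frac12\E_s\Big[W_s\int_0^{T-s}X_s(\hat\cR_r)\,dr\Big]-\frac12\E_s\big[W_s\hat L(\cR_s)\big]+\text{negligible}.
\end{equation}

\emph{Step 2: the first term.} Condition on $X$, and apply Proposition \ref{p:coll}(ii) to $\hat X$ with $\mu=X_s$. For smooth $g$, Taylor's formula gives $\|\hat P_vg-p_v*g\|_\infty\le CvR^{-1}\|g\|_{C^3}$. So by \eqref{eq:cons},
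\[
\int_0^T\|\hat P_vKX_s\|_\infty\,dv\le\int_0^T\|p_{v+\eps}*X_s\|_\infty\,dv+\text{negligible}\preceq1.
\]
Hence the $\star$-norm of $KX_s$ on the second lattice is $\preceq1$. The first term of \eqref{eq:Phi} is therefore $\preceq\eps^{1/6}$.

\emph{Step 3: the second term.} Here $\hat L$ depends on $X$ through the potential, and we must remove its dependence on the recent past. For every admissible potential,
\begin{equation}\label{eq:crude}
|\hat L(\cR_s)|\le\Xi\,X_s(f)\preceq1.
\end{equation}
So the times $s<\delta$ contribute $\preceq\delta$. Let $s\ge\delta$ and $v=V_s-V_{s-\delta}\ge0$. By \eqref{eq:br} and Proposition \ref{p:bounds}(iii), for every admissible $V$,
\[
\hat\E^V\hat M_{T-s}(v)^2\le N^{o(1)}\la v,v\ra\le N^{o(1)}\Lambda_N\int_{s-\delta}^sX_r(1)\,dr\preceq\delta.
\]
Use \eqref{eq:score} along the segment from $V_{s-\delta}$ to $V_s$, with \eqref{eq:crude} and the Cauchy--Schwarz inequality. Replacing $\E_s$ by $\E_{s-\delta}$ changes the second term by $\preceq\sqrt\delta$.

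Under $\E_{s-\delta}$, the process $\hat X$ is conditionally independent of $X$ given $\cF_{s-\delta}$. We may therefore treat $f$ as known at time $s-\delta$. Put
\[
W'=\exp\Big(-I_{s-\delta}-\frac12X_{s-\delta}(P_\delta f)\Big).
\]
By \eqref{eq:duh}, \eqref{eq:BR} and $\|f\|_\infty\preceq1$, we have $W_s-W'\preceq\sqrt\delta$. By \eqref{eq:crude}, we may replace $W_s$ by $W'$ at a cost $\preceq\sqrt\delta$.

Finally, let $\nu(y)=\sup_V\hat\E^V\hat L_T(\{y\})$, where the supremum is over admissible potentials. Proposition \ref{p:bounds}(iii) and \eqref{eq:loc} give $\sum_y\nu(y)\preceq1$. Condition on $\cF_{s-\delta}$ and $\hat X$, and apply Proposition \ref{p:coll}(i):
\[
\big|\E_{s-\delta}[W'\hat L(\cR_s)]\big|\le\sum_y\nu(y)\,\E\big|\E[\cR_s(y)\mid\cF_{s-\delta}]\big|\preceq\eps^{1/6}.
\]
This completes the proof.
\end{proof}

\section{Singularity of the limit}

We need one result on super-Brownian motion. Le Gall \cite{LG} proved that, without drift and in $d=4$, the total occupation measure is almost surely a constant multiple of the Hausdorff measure on the range with gauge $r^4\log(1/r)\log\log\log(1/r)$. The total occupation measure is finite. So $L_T$ is carried by a set of zero Hausdorff measure for the gauge $r^4\log(1/r)$. By the mass distribution principle, almost surely
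\begin{equation}\label{eq:thick}
\limsup_{r\downarrow0}\frac{L_T(B(x,r))}{r^4\log(1/r)}=\infty\qquad\text{for $L_T$-almost every }x.
\end{equation}
We show that such thick points are incompatible with an absolutely continuous killing term.

\begin{proof}[Proof of Theorem \ref{t:sing}]
Super-Brownian motions with different constant drifts have equivalent laws on $[0,T]$, so we may take $\theta_0=0$. Let $\mathbf P$ be the law of $X$ and $\mathbf Q$ that of super-Brownian motion. Suppose they are not singular. Let $\mathbf S$ be the normalization of $\mathbf P\wedge\mathbf Q$. Its density processes $Z$ and $Z'$, with respect to $\mathbf P$ and $\mathbf Q$, are bounded martingales. Both are bounded away from zero on $[0,T]$, $\mathbf S$-almost surely.

\emph{Step 1: $A_T$ has a density under $\mathbf S$.} The process $M^0_t(\phi)=X_t(\phi)-X_0(\phi)-L_t(\Delta\phi/6)$ is a $\mathbf Q$-martingale with bracket $2L_t(\phi^2)$. By \eqref{eq:MP}, $A(\phi)=M(\phi)-M^0(\phi)+\theta L(\phi)$. By Girsanov's theorem for absolutely continuous changes of measure \cite[Theorem III.3.11]{JS},
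\[
M(\phi)-\int\frac{d\la M(\phi),Z\ra}{Z_-}\qquad\text{and}\qquad M^0(\phi)-\int\frac{d\la M^0(\phi),Z'\ra}{Z'_-}
\]
are $\mathbf S$-local martingales. So $A(\phi)$ is a continuous $\mathbf S$-semimartingale. By \eqref{eq:hol} its quadratic variation is zero, and so its local martingale part vanishes. The Kunita--Watanabe inequality now gives a finite random variable $Y$, not depending on $\phi$, such that
\begin{equation}\label{eq:KW}
|A_T(\phi)|\le Y\,L_T(\phi^2)^{1/2}\qquad\mathbf S\text{-a.s., for each }\phi\in C^3_c(\R^4).
\end{equation}

Fix a smooth $\psi$ with $1_{B(0,3)}\le\psi\le1_{B(0,4)}$. For $r=2^{-n}$ and $w\in r\Z^4$, put $\psi_{n,w}=\psi((\cdot-w)/r)$. Almost surely, $A_T$ is linear and satisfies \eqref{eq:KW} on the countable rational span of these functions. So there is $g\in L^2(L_T)$ with $A_T(\psi_{n,w})=L_T(g\psi_{n,w})$ for all $n$ and $w$. By the Lebesgue--Besicovitch differentiation theorem, for $L_T$-almost every $x$ there is $C_x<\infty$ such that
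\begin{equation}\label{eq:bes}
\int_{B(x,r)}|g|\,dL_T\le C_xL_T(B(x,r))\qquad\text{for all small }r.
\end{equation}

\emph{Step 2: there are no thick points under $\mathbf S$.} Take $r=2^{-n}$ and $\eps=r^{200}$. Since $\|\psi_{n,w}\|_\diamond\le Cr^{-3}$, \eqref{eq:rate} gives
\[
\mathbf P\big(|A_T(\psi_{n,w})-A^\eps_T(\psi_{n,w})|>r^4\big)\le Cr^{16}.
\]
There are at most $Cr^{-8}$ points $w$ with $|w|\le1/r$. By the Borel--Cantelli lemma, none of these events occurs for large $n$, $\mathbf P$-a.s.\ and hence $\mathbf S$-a.s.

Fix $x$ satisfying \eqref{eq:bes}, and choose $w$ with $|w-x|\le r$. Then $1_{B(x,2r)}\le\psi_{n,w}\le1_{B(x,5r)}$. For large $n$, the Cauchy--Schwarz inequality and Gaussian tails give
\[
\int(K_\eps L_T)^2\psi_{n,w}\,dy\ge cr^{-4}L_T(B(x,r))^2,\qquad\int K_\eps L_T\,\psi_{n,w}\,dy\le L_T(B(x,8r))+r^5L_T(1).
\]
Insert these bounds into \eqref{eq:Aeps}, and use $c_\eps\le Cn$ and \eqref{eq:bes}. For large $n$,
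\[
\frac c2\,r^{-4}L_T(B(x,r))^2\le(Cn+C_x)L_T(B(x,8r))+2r^4.
\]
Thus $\Theta_n=2^{4n}L_T(B(x,2^{-n}))/n$ satisfies $\Theta_n^2\le C_x'(\Theta_{n-3}+1)$ for large $n$. It follows that $(\Theta_n)$ is bounded. This contradicts \eqref{eq:thick}, because $\mathbf S\ll\mathbf Q$ and $L_T\ne0$.
\end{proof}

\appendix
\section{Random walk estimates and the constant}

\begin{lemma}\label{l:rw}
(a) If $h$ is a probability kernel with $h\le C/N$, then $hP_t(x)\le CN^{-3}(t+N^{-1})^{-2}$. Also $P_t(x)\le e^{-Nt}1_{\{x=0\}}+CN^{-3}(t+N^{-1})^{-2}$.

\smallskip\noindent
(b) For $\eps\le t\le3$ and $0\le j\le4$, both $\sup_x|N^3J^jP_t(x)-p_t(x)|$ and $\sum_x|J^jP_t(x)-N^{-3}p_t(x)|$ are negligible. Consequently, for $w\in\LL$ and $\max(\eps,t/2)\le t'\le t\le1$,
\[
\sum_x|P_{t'}(x+w)-P_t(x)|\le C\Big(\frac{|w|}{\sqrt t}+\frac{t-t'}t\Big)+\text{negligible}.
\]
(c) The limit in \eqref{eq:b} exists, and for $1/N\le t\le1$,
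\[
\int_0^tm_0(r)\,dr=b\log(Nt/4)+b_*+O\big(R^{-1/4}\log N+(Nt)^{-1}\big).
\]
\end{lemma}

\begin{proof}
For $k\in[-\pi R,\pi R]^4$ let $\chi(k)=\sum_xJ(x)e^{i\sqrt Nk\cdot x}$. Taylor's formula gives
\[
\chi(k)=1-\big(\tfrac16+O(R^{-1})\big)\sum_ik_i^2+O(|k|^4).
\]
Up to $O(R^{-4})$, $\chi$ is a product of four normalized Dirichlet kernels. Hence $|\chi(k)|\le1-c(|k|^2\wedge1)$ for large $R$. Parseval's identity gives $\int\chi^2\,dk\le C$. With these three bounds, Fourier inversion gives the local limit theorem
\begin{equation}\label{eq:lclt}
\sup_x|R^4J^n(x)-p_n(\sqrt Nx)|\le Cn^{-2}(n^{-1}+R^{-1}),\qquad n\ge1.
\end{equation}
(The case $n=1$ is trivial.) Averaging over a Poisson number of steps proves (a). It also bounds the supremum in (b) by $Ct^{-2}(R^{-1}+(Nt)^{-1/2})+N^3e^{-Nt}$. For the sum in (b), use this bound on a ball whose radius is a small power of $N$, and Chebyshev's inequality outside it. The last claim of (b) follows from the same estimate for Gaussian densities.

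For (c), let $n\ge2$. Then $R^4J^n(0)$ is $R^4/|\cN|$ times the probability that a walk of $n-1$ steps ends in $\cN$. After multiplication by $\sqrt N$, each step can be coupled within distance $C/R$ to a uniform variable on $[-1,1]^4$, except with probability $O(R^{-4})$. Sums of uniform variables have bounded densities, so $|R^4J^n(0)-U_n|\le Cn/R$. Letting $R\to\infty$ in \eqref{eq:lclt} gives $U_n=bn^{-2}+O(n^{-3})$. Use the coupling bound for $n\le R^{1/4}$ and \eqref{eq:lclt} for larger $n$. Since $J(0)=U_1=0$, we get
\[
|R^4J^n(0)-U_n|\le CR^{-1/4}n^{-2},\qquad n\ge1.
\]
Let $m(\tau)=q_1(\tau)+2\int_\tau^{2\tau}q_2(v)\,dv$. Poisson averaging in \eqref{eq:m} gives
\[
\big|N^{-1}m_0(\tau/N)-m(\tau)\big|\le\frac{CR^{-1/4}}{1+\tau},\qquad m(\tau)=\frac b\tau+O(\tau^{-2})\quad(\tau\ge1).
\]
Integrating over $\tau\in[0,Nt]$ proves (c).
\end{proof}

\end{document}
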